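\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\br}{br}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sep}{\mathrm{sep}}
\renewcommand{\O}{\mathcal{O}}

\title{Recovering a local field from its ramification filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\keywords{Local field, ramification filtration, local Grothendieck conjecture, Artin--Schreier theory, field of norms}
\subjclass{11S15, 11S20; 12F10}

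\begin{abstract}
We prove the local analogue of Grothendieck's anabelian conjecture for complete discretely valued fields with an arbitrary perfect residue field of characteristic $p$, in equal and in mixed characteristic. A continuous homomorphism between the absolute Galois groups of two such fields comes from an embedding of fields if and only if it respects the upper ramification filtrations for large indices, up to an affine change of index. For fields of characteristic $p$ we also prove the isomorphism version with no condition on the residue fields, using the filtration of Abbes and Saito.

\bigskip

Nous démontrons l'analogue local de la conjecture anabélienne de Grothendieck pour les corps complets de valuation discrète à corps résiduel parfait quelconque de caractéristique $p$. Un homomorphisme continu entre leurs groupes de Galois absolus provient d'un plongement de corps si et seulement s'il respecte asymptotiquement les filtrations de ramification. En caractéristique $p$, nous traitons aussi les isomorphismes sans hypothèse sur les corps résiduels.
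\end{abstract}
\maketitle

\section{Introduction}

Let $p$ be a prime and let $K$ be a field which is complete for a discrete valuation $v_K$ and has perfect residue field of characteristic $p$. Such a field will be called a {\em local field}; its residue field need not be finite. Put $G_K=\Gal(K^\sep/K)$. If $E$ is a second local field, an {\em embedding} will be a field homomorphism
\[
j:E^\sep\longrightarrow K^\sep
\]
such that $j(E)\subset K$ and $v_K\circ j$ is a positive multiple of $v_E$. It {\em induces} the homomorphism $\alpha:G_K\to G_E$ defined by
\begin{equation}\label{eq:induce}
g\circ j=j\circ\alpha(g)\qquad\text{for all } g\in G_K.
\end{equation}
The local anabelian problem asks: which continuous homomorphisms $G_K\to G_E$ arise in this way?

Some condition is needed, since non-isomorphic finite extensions of $\Q_p$ can have isomorphic absolute Galois groups \cite{JR}. The {\em local analogue of the Grothendieck conjecture} is the statement that an isomorphism which preserves the upper ramification filtration $(G_K^u)_{u\geq0}$ is induced by an isomorphism of fields. It has been proved for the following classes of fields:
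\begin{enumerate}
\item Finite extensions of $\Q_p$, by S. Mochizuki \cite{Mo97};
\item Local fields of any characteristic with finite residue field, by V. Abrashkin \cite{Ab00}, \cite{Ab10};
\item Local fields of characteristic zero whose residue field is algebraic over $\F_p$ and satisfies a quasi-finiteness condition at $p$, by A. Minamide and S. Tsujimura \cite{MT}.
\end{enumerate}
The last result builds on work of T. Murotani \cite{Mu}, who recovered several invariants of a general local field from its filtered Galois group and, under additional hypotheses, its isomorphism class. For finite extensions of $\Q_p$, open homomorphisms are treated by Hodge--Tate theory in \cite{Mo12}. Certain two-dimensional local fields are treated in \cite{Ab03}, with a filtration adapted to them. To our knowledge the problem has remained open for general perfect residue fields, and in particular for algebraically closed ones, where $G_K$ is its own inertia group.

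In this article we solve the problem for all local fields. We allow homomorphisms which are neither injective nor open, and we use only the tail of the filtration.

\begin{definition}
A continuous homomorphism $\alpha:G_K\to G_E$ is {\em asymptotically filtered} if there are real numbers $\lambda>0$ and $\mu$ such that
\[
\alpha\big(G_K^{\lambda u+\mu}\big)=G_E^u\qquad\text{for all sufficiently large } u.
\]
\end{definition}

\begin{theorem}\label{th:main}
Let $K,E$ be local fields with residue characteristic $p$. A continuous homomorphism $\alpha:G_K\to G_E$ is induced by an embedding $E^\sep\to K^\sep$ if and only if it is asymptotically filtered. The embedding is unique in characteristic zero, and unique up to powers of Frobenius in characteristic $p$.
\end{theorem}

\begin{corollary}\label{cor:isom}
Every asymptotically filtered isomorphism $G_K\to G_E$ is induced by a unique valuation preserving isomorphism $E^\sep\to K^\sep$, and this isomorphism maps $E$ onto $K$. In particular the local analogue of the Grothendieck conjecture holds for all perfect residue fields of characteristic $p$.
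\end{corollary}

In equal characteristic the residue field does not have to be perfect. For any complete discretely valued field $K$, let $G_K^{(r)}$, $r\in\Q_{>0}$, be the non-logarithmic ramification filtration of A. Abbes and T. Saito \cite{AS}.

\begin{theorem}\label{th:imperfect}
Let $K,E$ be complete discretely valued fields of characteristic $p$ with arbitrary residue fields. Let $\alpha:G_K\to G_E$ be an isomorphism of profinite groups with $\alpha(G_K^{(r)})=G_E^{(r)}$ for all sufficiently large $r$. Then $\alpha$ is induced by a unique valuation preserving isomorphism $E^\sep\to K^\sep$, and this isomorphism maps $E$ onto $K$.
\end{theorem}

We do not treat fields of characteristic zero with imperfect residue field.

Let us describe the method in characteristic $p$. Let $t$ be a uniformizer of $E$. The Artin--Schreier character of $y^pt^{-N}$ pulls back under $\alpha$ to the character of some element $b_N(y)\in K^\sep$. We will show that the required embedding is given by a limit of ratios of differentials,
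\[
j(y)^p=\lim_{N\to\infty}\frac{db_N(y)}{db_N(1)}.
\]
Additivity and equivariance of these ratios, up to a small error, are easy. Convergence and multiplicativity come from the Galois module structure. In an extension with group $\langle\sigma,\tau\rangle\cong(\Z/p)^2$ and a single large jump, the operators $\tau-1$ and $\sigma-1$ are nearly proportional. We can prescribe their ratio, and so express multiplication by a given element through the Galois action.

The use of differentials to measure Artin--Schreier characters is that of K. Kato's refined Swan conductor \cite{Ka}. The principle that equivariance forces linearity appears in a theorem of J.-M. Fontaine on endomorphisms of $\mathbb{C}_p$ \cite{Fo03}.

Section \ref{sec:diff} contains two estimates, which are used in section \ref{sec:charp} to settle the case of characteristic $p$. In section \ref{sec:mixed} we pass to characteristic zero by means of the field of norms, as Abrashkin did for finite residue fields. Theorem \ref{th:imperfect} is proved in section \ref{sec:imperfect}, which ends with two examples.

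\section{Notation}

The valuation $v_K$ is normalized by $v_K(K^\times)=\Z$ and is extended to $K^\sep$. Let $L$ be a finite separable extension of a local field $K$, with ramification index $e$ and different exponent $D$, and put $d=D-e+1$. The Herbrand function $\psi_{L/K}(u)$ equals $eu-d$ for large $u$, so that by \cite[ch. IV]{Se}
\begin{equation}\label{eq:herbrand}
G_K^u=G_L^{eu-d}\qquad\text{for all sufficiently large } u.
\end{equation}
For a continuous character $\chi:G_L\to\F_p$ we define the {\em break}
\[
\br_K(\chi)=\sup\{u\geq0:\chi(G_K^u\cap G_L)\neq0\},
\]
with $\br_K(\chi)=0$ if this set is empty. Notice that it is measured in the numbering of $K$.

In characteristic $p$ we write $\wp(x)=x^p-x$. For $b\in L$, the character $[b]:G_L\to\F_p$ is given by $g\mapsto gx-x$, where $\wp(x)=b$. This identifies $L/\wp(L)$ with $\Hom(G_L,\F_p)$. If $j$ induces $\alpha$, then $[y]\circ\alpha=[j(y)]$.

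The letter $N$ will always run through the positive integers congruent to $1$ modulo $p$, and $O(1)$ denotes a quantity which is bounded as $N\to\infty$.

We begin with the easy direction of theorem \ref{th:main}.

\begin{lemma}\label{lem:easy}
The homomorphism induced by an embedding $j$ is asymptotically filtered.
\end{lemma}
\begin{proof}
Identify $E$ with $j(E)$. Let $E_1$ be the closed subfield of $K$ generated by $E$ and the Teichmüller representatives of $K$. A uniformizer of $E$ is a uniformizer of $E_1$, so Eisenstein polynomials over unramified extensions of $E$ remain Eisenstein after base change to $E_1$. Hence this base change does not alter the inertia group of a finite Galois extension, nor its filtration, and $G_{E_1}^u$ maps onto $G_E^u$. The extension $K/E_1$ is finite. For its separable part we apply eq. (\ref{eq:herbrand}). Its purely inseparable part does not change the filtered Galois group, since it is given by a power of Frobenius.
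\end{proof}

\section{Differentials of Artin--Schreier characters}\label{sec:diff}

In this section $K$ is a local field of characteristic $p$, with valuation $v=v_K$ and uniformizer $s$. The derivation $\delta=s\,d/ds$ has kernel $K^p$ on $K$. It extends uniquely to $K^\sep$, and the extension commutes with $G_K$.

\begin{lemma}\label{lem:diff}
Let $L/K$ be finite and separable, and let $\lambda>0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\chi_N\in\Hom(G_L,\F_p)$ and $\br_K(\chi_N)\leq\lambda N+O(1)$, then $\chi_N=[b_N]$ for elements $b_N\in L$ with
\begin{equation}\label{eq:growth}
v(b_N)\geq-\lambda N-O(1).
\end{equation}
\item If $b_N\in L$ satisfy (\ref{eq:growth}) and $[b_N]=0$ for all $N$, then
\[
v(\delta b_N)\geq-\lambda N/p-O(1).
\]
\item If $b_N\in L$ satisfy (\ref{eq:growth}) and one of the sequences $\br_K[b_N]$ and $-v(\delta b_N)$ is $\lambda N+O(1)$, then the two sequences agree for large $N$.
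\end{enumerate}
\end{lemma}
\begin{proof}
Let $\pi$ be a uniformizer of $L$ and $\partial=\pi\,d/d\pi$. On $L$ we have $\delta=(\partial s/s)^{-1}\partial$. Since $ds/d\pi$ generates the different, $v(\partial s/s)=d/e$. Therefore
\begin{equation}\label{eq:bounded}
v(\delta b)\geq v(b)-d/e\qquad\text{for } b\in L,
\end{equation}
with equality when the integer $ev(b)$ is prime to $p$.

Call $b$ {\em reduced} if either $v(b)\geq0$, or $n=-ev(b)$ is positive and prime to $p$. In the first case $[b]$ is unramified. In the second case its upper jump in $G_L$ is $n$. By eq. (\ref{eq:herbrand}), a reduced element satisfies
\begin{equation}\label{eq:reduced}
\br_K[b]=-v(\delta b)=-v(b)+d/e
\end{equation}
as soon as one of these three numbers exceeds a constant depending only on $L/K$.

The residue field is perfect, so we can successively remove leading polar terms whose order is divisible by $p$. Thus every $b\in L$ can be written as
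\[
b=b^0+\wp(c),\qquad b^0\text{ reduced},\qquad v(c)\geq\min(v(b),0)/p.
\]
When $[b]=0$ we can take $b^0=0$. Part (a) now follows from eq. (\ref{eq:reduced}). If $b_N$ satisfies (\ref{eq:growth}), then $\delta b_N-\delta b_N^0=-\delta c_N$ has valuation at least $-\lambda N/p-O(1)$, by (\ref{eq:bounded}). This gives (b), and together with eq. (\ref{eq:reduced}) it gives (c).
\end{proof}

\begin{lemma}\label{lem:taylor}
Let $M/K$ be a finite separable extension with uniformizer $\pi$. Let $\sigma,\tau$ be $K$-automorphisms of $M$, trivial on the residue field, with
\[
v(\sigma\pi/\pi-1)=v(\tau\pi/\pi-1)=\beta>0.
\]
Then the unit $\theta=(\tau\pi-\pi)/(\sigma\pi-\pi)$ satisfies
\[
v\big((\tau-1)z-\theta\,(\sigma-1)z\big)\geq v(z)+2\beta\qquad\text{for all } z\in M.
\]
\end{lemma}
\begin{proof}
Write $z=\sum z_i\pi^i$ with Teichmüller coefficients, which are fixed by $\sigma$ and $\tau$. If $\sigma\pi=\pi(1+w)$, the binomial formula shows that $(\sigma-1)z$ and $w\sum iz_i\pi^i$ differ by an element of valuation at least $v(z)+2\beta$. The same holds for $\tau$, with $\theta w$ in place of $w$.
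\end{proof}

\section{Galois module structure and multiplication, equal characteristic}\label{sec:charp}

We work in a setting which will also cover theorem \ref{th:imperfect}. Keep $K$, $v$ and $\delta$ as in section \ref{sec:diff}. Let $E$ be a complete discretely valued field of characteristic $p$, with arbitrary residue field and with uniformizer $t$. Let $E'\supset E$ be a valued extension which is a local field with the same uniformizer $t$. Fix $E^\sep\subset E'^{\,\sep}$ and let $\rho:G_{E'}\to G_E$ be the restriction map. Write $v'=v_{E'}$, and let $\delta'$ be the derivation $t\,d/dt$ of $E'^{\,\sep}$. If $E$ is itself a local field, we can take $E'=E$.

\begin{proposition}\label{prop:core}
Let $\alpha:G_K\to G_E$ be a continuous homomorphism. Suppose that for some $\lambda>0$ and some $\mu$
\begin{equation}\label{eq:hyp}
\alpha\big(G_K^{\lambda u+\mu}\big)=\rho(G_{E'}^u)\qquad\text{for all sufficiently large } u.
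\end{equation}
Then there is a unique field homomorphism $j:E^\sep\to K^\sep$ which satisfies (\ref{eq:induce}) and $v\circ j=\lambda v'$. It maps $E$ into $K$.
\end{proposition}

The hypothesis will be used in the following form. Let $F/E$ and $L/K$ be finite separable extensions with $\alpha(G_L)\subset G_F$. Let $y_N\in F$ satisfy $v'(y_N)\geq-N-O(1)$ and $v'(\delta'y_N)=-N+O(1)$. By lemma \ref{lem:diff}(c) for $FE'/E'$, the character $[y_N]\circ\rho$ has break $-v'(\delta'y_N)$ for large $N$. By eq. (\ref{eq:hyp}), the character $[y_N]\circ\alpha$ of $G_L$ therefore satisfies
\begin{equation}\label{eq:transfer}
\br_K\big([y_N]\circ\alpha\big)=-\lambda\,v'(\delta'y_N)+\mu\qquad\text{for large } N.
\end{equation}
Since $\delta'(y^pt^{-N})=-y^pt^{-N}$, we obtain for every $y\in F^\times$
\begin{equation}\label{eq:basic}
\br_K\big([y^pt^{-N}]\circ\alpha\big)=\lambda\big(N-p\,v'(y)\big)+\mu\qquad\text{for large } N.
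\end{equation}

\begin{definition}
Let $y\in E^\sep$, and let $L/K$ be a finite separable extension such that $\alpha(G_L)$ fixes $y$. A sequence $b_N(y)\in L$ is {\em admissible for $y$} if it satisfies (\ref{eq:growth}) and $[b_N(y)]=[y^pt^{-N}]\circ\alpha$ on $G_L$.
\end{definition}

By eq. (\ref{eq:basic}) and lemma \ref{lem:diff}(a), admissible sequences exist in every such $L$. They remain admissible when $L$ is enlarged. By lemma \ref{lem:diff}(c), for $y\neq0$ and large $N$,
\begin{equation}\label{eq:val}
v(\delta b_N(y))=-\lambda N-\mu+p\lambda\,v'(y).
\end{equation}
Fix an admissible sequence $b_N(1)$ in $K$, and for large $N$ put
\[
\iota_N(y)=\frac{\delta b_N(y)}{\delta b_N(1)}.
\]
For two sequences in $K^\sep$ we write $A_N\approx B_N$ if $v(A_N-B_N)\to\infty$.

\begin{lemma}\label{lem:additive}
Up to $\approx$, the sequence $\iota_N(y)$ does not depend on the admissible sequence $b_N(y)$. For $y,y_1\in E^\sep$ and $g\in G_K$ we have
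\[
\iota_N(y+y_1)\approx\iota_N(y)+\iota_N(y_1),\qquad \iota_N(\alpha(g)y)\approx g\,\iota_N(y).
\]
If $y\neq0$, then $v(\iota_N(y))=p\lambda\,v'(y)$ for large $N$.
\end{lemma}
\begin{proof}
The difference of two admissible sequences for $y$ satisfies the hypothesis of lemma \ref{lem:diff}(b) over a common field $L$. The corresponding values of $\iota_N(y)$ thus differ by an element of valuation at least $\lambda N(1-1/p)-O(1)$. The sequence $b_N(y)+b_N(y_1)$ is admissible for $y+y_1$, and $g\,b_N(y)$ is admissible for $\alpha(g)y$. This gives the two relations, because $g$ commutes with $\delta$ and fixes $b_N(1)$. The last assertion is eq. (\ref{eq:val}).
\end{proof}

Let $\O$ be the valuation ring of $E^\sep$. The next lemma is the main step.

\begin{lemma}\label{lem:mult}
Let $a,c\in\O$ and suppose that the residue class of $a$ is not in $\F_p$. Then $\iota_N(a)$ is a Cauchy sequence and $\iota_N(ca)\approx\iota_N(c)\,\iota_N(a)$.
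\end{lemma}
\begin{proof}
Put $F=E(a,c)$, and fix a finite separable extension $L/K$ with $\alpha(G_L)\subset G_F$. Put $a_1=a^p$ if $p$ is odd, and $a_1=a$ if $p=2$. The group $\Lambda=\F_p+\F_pa_1$ has order $p^2$ and its non-zero elements are units. Consider the separable additive polynomial
\[
P(X)=\prod_{\ell\in\Lambda}(X-\ell).
\]
Let $m\equiv1\bmod p$ be a large integer, and let $x\in E^\sep$ be a root of $P(x)=t^{-m}$. Then $v'(x)=-m/p^2$. The map
\[
\kappa:G_L\longrightarrow\Lambda,\qquad g\longmapsto\alpha(g)x-x,
\]
is a homomorphism. Let $M$ be the fixed field of its kernel.

We first compute the ramification of $M/L$. Let $f:\Lambda\to\F_p$ be a non-zero linear form. Put $Q(X)=\prod_{\ell\in\ker f}(X-\ell)$ and $\gamma=Q(\ell_1)$, where $f(\ell_1)=1$. Then $\gamma$ is a unit of $F$ which does not depend on $m$, and $P=Q^p-\gamma^{p-1}Q$. Hence $\wp(Q(x)/\gamma)=\gamma^{-p}t^{-m}$ and
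\[
f\circ\kappa=[\gamma^{-p}t^{-m}]\circ\alpha.
\]
By eq. (\ref{eq:basic}), if $m$ is large then all these characters are non-zero and have the same break $\lambda m+\mu$. So $\kappa$ is onto, and $M/L$ is totally ramified with a single jump. By eq. (\ref{eq:herbrand}) this jump is $e(\lambda m+\mu)-d$, in both the upper and the lower numbering, where $e,d$ refer to $L/K$. Let $\sigma,\tau\in\Gal(M/L)$ correspond to $1,a_1\in\Lambda$. Lemma \ref{lem:taylor} applies to them, with a unit $\theta$ and with
\[
\beta=\frac{e(\lambda m+\mu)-d}{p^2e}\geq\frac{\lambda m}{p^2}-C,
\]
where $C$ is independent of $m$. Thus, for $z\in M$,
\begin{equation}\label{eq:gain}
v(z)\geq-\frac{\lambda m}{p^2}\quad\Longrightarrow\quad v\big((\tau-1)z-\theta(\sigma-1)z\big)\geq R_m:=\frac{\lambda m}{p^2}-2C.
\end{equation}
We may assume $R_m>0$. We now keep $m$ fixed, let $N\to\infty$, and distinguish two cases.

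\begin{itemize}[leftmargin=12pt]
\item Suppose that $p$ is odd. The coefficients of $P$ lie in $F^p$, so $\delta'x=-t^{-m}/P'(0)$ and $\delta'(P'(0))=0$. Put
\[
y_N=c^pt^{-N}\Big(x-\frac{t^{-m}}{2P'(0)}\Big)\in F(x).
\]
Using $N\equiv m\equiv1\bmod p$ we find $\delta'y_N=-c^pt^{-N}x$. We may assume $c\neq0$. By eq. (\ref{eq:transfer}) and lemma \ref{lem:diff}, there are $B_N\in M$ satisfying (\ref{eq:growth}), with $[B_N]=[y_N]\circ\alpha$ on $G_M$, such that $z_N=\delta B_N/\delta b_N(1)$ has
\[
v(z_N)=\lambda\,v'(c^px)\geq-\lambda m/p^2\qquad\text{for large } N.
\]
Replacing $x$ by $x+1$ adds $c^pt^{-N}$ to $y_N$, and replacing $x$ by $x+a^p$ adds $(ca)^pt^{-N}$. Therefore $(\sigma-1)B_N$ is admissible for $c$ and $(\tau-1)B_N$ is admissible for $ca$. It follows that
\[
(\sigma-1)z_N\approx\iota_N(c),\qquad(\tau-1)z_N\approx\iota_N(ca).
\]
In this case put $\theta_m=\theta$.

\item Suppose that $p=2$. Since $M=M^2\oplus M^2s$, the derivation $d/ds$ maps $M$ into $M^2$. Choose the admissible sequence $b_N(cx)$ in $M$. Then $\iota_N(cx)=z_N^2$ with $z_N\in M$. Assuming again $c\neq0$, lemma \ref{lem:additive} gives $v(z_N)=\lambda v'(cx)\geq-\lambda m/4$ for large $N$, and
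\[
\big((\sigma-1)z_N\big)^2\approx\iota_N(c),\qquad\big((\tau-1)z_N\big)^2\approx\iota_N(ca).
\]
In this case put $\theta_m=\theta^2$.
\end{itemize}

In both cases we apply (\ref{eq:gain}) to $z_N$. The same argument works with $1$ in place of $c$, for the same $M$ and $\theta_m$. So for all $N$ beyond a bound depending on $m$,
\[
v\big(\iota_N(ca)-\theta_m\,\iota_N(c)\big)\geq R_m\qquad\text{and}\qquad v\big(\iota_N(a)-\theta_m\big)\geq R_m.
\]
Since $R_m\to\infty$ as $m\to\infty$, the second inequality shows that $\iota_N(a)$ is Cauchy. Since $\iota_N(c)$ is integral for large $N$, the two together show that $\iota_N(ca)\approx\iota_N(c)\iota_N(a)$.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:core}]
The residue field of $\O$ is infinite, so every element of $\O$ is a difference of two elements with residue classes outside $\F_p$. By lemmas \ref{lem:additive} and \ref{lem:mult}, the sequence $\iota_N(y)$ is Cauchy for every $y\in\O$. It lies in a finite separable extension of $K$, which is complete, so it has a limit $\iota(y)\in K^\sep$. The same lemmas show that $\iota$ is a ring homomorphism satisfying (\ref{eq:induce}), with $v\circ\iota=p\lambda v'$. It extends to the fraction field $E^\sep$, and $\iota(E)\subset K$ by (\ref{eq:induce}).

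Let $t_1$ be any uniformizer of $E$. It is also a uniformizer of $E'$, so by eq. (\ref{eq:transfer}) the character $[\iota(t_1)^{-N}]=[t_1^{-N}]\circ\alpha$ has break $\lambda N+\mu$ for large $N$. If $\delta\iota(t_1)\neq0$, then lemma \ref{lem:diff}(c), applied with $p\lambda$ in place of $\lambda$, shows that this break is $p\lambda N+O(1)$, a contradiction. Thus $\iota(t_1)\in K^p$. The uniformizers generate $E^\times$, so $\iota(E)\subset K^p$. The elements of $\iota(E^\sep)$ are then separable over $K^p$, and so lie in $(K^\sep)^p$. Hence $j=\iota^{1/p}$ takes values in $K^\sep$ and has the required properties. By construction
\begin{equation}\label{eq:limit}
j(y)^p=\lim_{N\to\infty}\frac{\delta b_N(y)}{\delta b_N(1)}\qquad\text{for } y\in\O.
\end{equation}

Let $j_1$ be another homomorphism with these properties. Then $j_1(y)^pj_1(t)^{-N}$ is admissible for $y$. Computing with these sequences we get $\iota_N(y)\approx j_1(y)^p\,\iota_N(1)\approx j_1(y)^p$. Hence $j_1=j$.
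\end{proof}

\begin{corollary}\label{cor:charp}
Theorem \ref{th:main} holds when $K$ and $E$ have characteristic $p$.
\end{corollary}
\begin{proof}
Existence is proposition \ref{prop:core} with $E'=E$. Let $j_1$ be any embedding inducing $\alpha$. If $j_1(t)\in K^p$ then $j_1(E)\subset K^p$, because the residue field of $E$ is perfect. In that case $j_1^{1/p}$ is again an embedding inducing $\alpha$. After finitely many such steps we have $\delta j_1(t)\neq0$. By lemma \ref{lem:diff}(c), the break of $[j_1(t)^{-N}]$ is then $v(j_1(t))N+O(1)$. Comparing with eq. (\ref{eq:basic}) gives $v(j_1(t))=\lambda$, so $j_1=j$ by proposition \ref{prop:core}.
\end{proof}

\section{Fields of norms, mixed characteristic}\label{sec:mixed}

In this section $K,E$ are local fields and $\alpha:G_K\to G_E$ is asymptotically filtered, with constants $\lambda,\mu$.

\begin{lemma}\label{lem:char}
The fields $K$ and $E$ have the same characteristic.
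\end{lemma}
\begin{proof}
There is a continuous homomorphism $f:G_E\to\Z_p$ which is non-zero on inertia. In characteristic zero it comes from the cyclotomic character, and in characteristic $p$ from Artin--Schreier--Witt theory. Its upper jumps $u_1<u_2<\cdots$ tend to infinity. In characteristic zero $u_{n+1}-u_n$ is eventually constant \cite{Wy}, while in characteristic $p$ we have $u_{n+1}\geq pu_n$ \cite{Sch}. The large jumps of $f\circ\alpha$ are the numbers $\lambda u_n+\mu$. So the jumps of $f\circ\alpha$ grow linearly if and only if those of $f$ do.
\end{proof}

From now on both fields have characteristic zero. Let $C_K$ be the completion of $K^\sep$, let $C_K^\flat$ be its tilt, and let $y\mapsto y^\sharp$ be the multiplicative map $C_K^\flat\to C_K$. We will use the following known results.

\begin{enumerate}[label=(\Alph*)]
\item (Fontaine--Wintenberger \cite[\S\S1--4]{Wi}.) Let $\eta:G_K\to\Z_p^\times$ be a continuous character with $\eta(G_K^0)$ open, and let $H=\ker\eta$. There is a local field $X_K$ of characteristic $p$, the field of norms, and an isometric action of $G_K$ on $X_K^\sep$ which identifies $H$ with $G_{X_K}$. Under this identification
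\[
G_{X_K}^{\psi_K(u)}=G_K^u\cap H,\qquad\text{where }\ \psi_K(u)=\int_0^u[\eta(G_K^0):\eta(G_K^w)]\,dw.
\]
The completion of $X_K^\sep$ is $G_K$-equivariantly isomorphic to $C_K^\flat$.

\item (Tate \cite[\S3.3]{Ta}.) For every finite extension $L/K$ we have $C_K^{G_L}=L$. If $\eta$ is as in (A), and $z\in C_K$ satisfies $gz=\eta(g)z$ for all $g\in G_K$, then $z=0$.

\item (Fontaine \cite{Fo94}.) The ring homomorphism $\vartheta_K:W(\O_{C_K^\flat})\to\O_{C_K}$, which sends the Teichmüller lift $\langle y\rangle$ to $y^\sharp$, is surjective. If $\varepsilon=(1,\zeta_p,\zeta_{p^2},\ldots)$ is a compatible system of primitive roots of unity, then $\sum_{i=0}^{p-1}\langle\varepsilon^{1/p}\rangle^i$ generates its kernel.
\end{enumerate}

The descent from the tilt in the next proof is a form of the uniqueness of the Galois-fixed point on the Fargues--Fontaine curve \cite{FF}.

\begin{proof}[Proof of theorem \ref{th:main}]
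By lemmas \ref{lem:easy} and \ref{lem:char} and corollary \ref{cor:charp}, it remains to prove existence and uniqueness in characteristic zero.

Let $\chi$ be the $p$-adic cyclotomic character of $G_E$ and let $\eta=\chi\circ\alpha$. For large $u$ the group $\eta(G_K^{\lambda u+\mu})=\chi(G_E^u)$ is open, so (A) applies to both $\eta$ and $\chi$. Let $H_K$ and $H_E$ be their kernels. Since $H_K=\alpha^{-1}(H_E)$, we have for large $u$
\[
\alpha\big(G_K^{\lambda u+\mu}\cap H_K\big)=G_E^u\cap H_E.
\]
The indices $[\eta(G_K^0):\eta(G_K^{\lambda u+\mu})]$ and $[\chi(G_E^0):\chi(G_E^u)]$ have a constant ratio $r>0$ for large $u$. Hence $\psi_K(\lambda u+\mu)-r\lambda\,\psi_E(u)$ is eventually constant. This shows that the restriction $G_{X_K}\to G_{X_E}$ of $\alpha$ is asymptotically filtered.

By proposition \ref{prop:core} this restriction is induced by an embedding $j^\flat:X_E^\sep\to X_K^\sep$. For $g\in G_K$, the map $g\circ j^\flat\circ\alpha(g)^{-1}$ induces the same homomorphism on $H_K$ and scales valuations by the same factor. By uniqueness it equals $j^\flat$. Passing to completions, we get a continuous field homomorphism $j^\flat:C_E^\flat\to C_K^\flat$ which satisfies (\ref{eq:induce}) for all $g\in G_K$.

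Let $\varepsilon\in C_E^\flat$ be as in (C), and put $y=j^\flat(\varepsilon)$. This is a principal unit different from $1$, and $gy=y^{\eta(g)}$ for $g\in G_K$. So $z=\log y^\sharp$ satisfies $gz=\eta(g)z$, and $z=0$ by (B). Thus $y$ is a non-trivial compatible system of roots of unity of $p$-power order. After composing $j^\flat$ with an integral power of the Frobenius automorphism of $C_K^\flat$, we may assume that $(y^{1/p})^\sharp$ is a primitive $p$-th root of unity. Then $\vartheta_K\circ W(j^\flat)$ kills the generator of $\ker\vartheta_E$ given in (C). It therefore induces a ring homomorphism
\[
j:\O_{C_E}\longrightarrow\O_{C_K}
\]
satisfying (\ref{eq:induce}). Every non-zero element of $\O_{C_E}$ has a power which is a unit times a power of $p$. So $j$ preserves the $p$-adic valuation and extends to $C_E$. If $F/E$ is finite, then $j(F)$ is fixed by the open subgroup $\alpha^{-1}(G_F)$. By (B) we get $j(E^\sep)\subset K^\sep$ and $j(E)\subset K$. This proves existence.

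Let $j_1$ be another embedding inducing $\alpha$. On roots of unity of $p$-power order we have $j_1=j^{\,c}$ for some $c\in\Z_p^\times$. Let $F/E$ be finite and let $L$ be the fixed field of $\alpha^{-1}(G_F)$. For $a\in F^\times$, the Kummer cocycles of $j(a)$ and $j_1(a)$ are obtained by applying $j$ and $j_1$ to the pull-back under $\alpha$ of the Kummer cocycle of $a$. Hence
\[
j_1(a)=j(a)^c\quad\text{in }\ \varprojlim_n L^\times/(L^\times)^{p^n}.
\]
Taking $a=p$ gives $c=1$. If $a$ is a principal unit, then $j_1(a)/j(a)$ is a principal unit of $L$ which is a $p^n$-th power for every $n$, so it equals $1$. The principal units generate $F$ as a field. Therefore $j_1=j$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:isom}]
The inverse $\alpha^{-1}$ is also asymptotically filtered. Let $j$ and $j'$ be embeddings inducing $\alpha$ and $\alpha^{-1}$. In characteristic $p$ we take those of proposition \ref{prop:core}, which scale valuations by $\lambda$ and $\lambda^{-1}$. Both composites preserve valuations and induce the identity, so by uniqueness they are the identity. Thus $j$ is an isomorphism mapping $E$ onto $K$, and it preserves the normalized valuations. It is unique by theorem \ref{th:main}, since a non-trivial power of Frobenius does not preserve valuations.
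\end{proof}

\section{Imperfect residue fields}\label{sec:imperfect}

Let $K=k((s))$, where $k$ is any field of characteristic $p$. We will use a generic perfection of the residue field, in the manner of J. Borger \cite{Bo}. Choose a $p$-basis $(T_i)_{i\in I}$ of $k$ and indeterminates $(U_i)_{i\in I}$. Let $k'$ be the perfect closure of $k(U_i:i\in I)$, and let $K'=k'((s))$. By the lifting property of $p$-bases, there is a unique continuous embedding $K\to K'$ which induces the inclusion $k\subset k'$ on residue fields and satisfies
\[
s\longmapsto s,\qquad T_i\longmapsto T_i+U_is.
\]
We regard $K$ as a subfield of $K'$ in this way, and we let $\rho_K:G_{K'}\to G_K$ be the restriction map.

In characteristic $p$, an extension is called {\em tangentially dominant} if the map $\Omega^1_{\O_K}\otimes\bar k\to\Omega^1_{\O_{K'}}\otimes\bar k'$ induces an injection of symmetric algebras. Our extension has this property, since $ds\mapsto ds$ and $dT_i\mapsto U_i\,ds$. Saito \cite{Sa} proved that for a tangentially dominant extension, $G_{K'}^{(r)}$ maps onto $G_K^{(r)}$ for every rational $r>1$. As $k'$ is perfect, $G_{K'}^{(u+1)}=G_{K'}^u$, and so
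\begin{equation}\label{eq:saito}
\rho_K(G_{K'}^u)=G_K^{(u+1)}\qquad\text{for rational } u>0.
\end{equation}
The union of these groups is dense in the wild inertia group of $K$ \cite{AS}. The image of $\rho_K$ also maps onto the tame quotient, because $s$ is a common uniformizer and $k$ is separably closed in $k'$. Hence $\rho_K$ is surjective.

Let $v$ be the valuation of $K'$, and let $\delta=s\,d/ds$ be its derivation. Let $\partial_s$ and $\partial_i$ be the continuous derivations of $K$ dual to $s$ and the $T_i$. Comparing values on $s$ and on the $T_i$, we find
\begin{equation}\label{eq:generic}
\delta b=s\,\partial_sb+s\sum_{i\in I}U_i\,\partial_ib\qquad\text{for } b\in K.
\end{equation}
The sum converges, since each coefficient of $b$ is killed by all but finitely many $\partial_i$. Let $S$ be the closure of $K+\sum_iKU_i$ in $K'$. The elements $1$ and $U_i$ of $k'$ are linearly independent over $k$, which has two consequences. First, the valuation of the right hand side of (\ref{eq:generic}) is the minimum of the valuations of its terms. In particular $K\cap K'^{\,p}=K^p$. Second, the residue classes of integral elements of $S$ are polynomials of degree at most one in the $U_i$, with coefficients in $k$.

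\begin{lemma}\label{lem:descent}
Every character $\chi\in\Hom(G_K,\F_p)$ is of the form $[b]$, with $b\in K$ and $v(b)\geq-\br_{K'}(\chi\circ\rho_K)-2$.
\end{lemma}
\begin{proof}
Choose $b\in K$ with $[b]=\chi$ and with least pole order $n$. We may assume $n\geq3$. By minimality, either $p\nmid n$ or the leading coefficient of $b$ is not in $k^p$. So $v(\delta b)\leq-n+1$ by eq. (\ref{eq:generic}). In $K'$ write $b=b^0+\wp(c)$, with $b^0$ reduced and $v(c)\geq-n/p>-n+1$. Then $v(\delta b^0)=v(\delta b)$. Hence the break of $[b^0]=\chi\circ\rho_K$ is at least $n-1$.
\end{proof}

\begin{proof}[Proof of theorem \ref{th:imperfect}]
Construct $K'$ and $E'$ as above. By eq. (\ref{eq:saito}) we have $\alpha\rho_K(G_{K'}^u)=\rho_E(G_{E'}^u)$ for large rational $u$. This extends to large real $u$ by compactness, since $G^u=\bigcap_{w<u}G^w$. Apply proposition \ref{prop:core} to $\alpha\rho_K$, with $\lambda=1$ and $\mu=0$. We obtain a unique valuation preserving homomorphism $j:E^\sep\to K'^{\,\sep}$ inducing $\alpha\rho_K$, and $j(E)\subset K'$. We will show that $j(E)\subset K$.

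For $y\in\O_E$, the character $[y^pt^{-N}]\circ\alpha$ is defined on $G_K$. By lemma \ref{lem:descent} and eq. (\ref{eq:basic}), we can choose the admissible sequence $b_N(y)$ in $K$. Then $\delta b_N(y)\in S$. Put
\[
\ell_N=s^N\delta b_N(1)\in S,
\]
which is a unit for large $N$ by eq. (\ref{eq:val}). Let $z=j(y)^p$. Applying eq. (\ref{eq:limit}) to $y$ and $y^2$, we see that the distances of $z\ell_N$ and $z^2\ell_N$ from $S$ tend to zero.

Suppose that $z\notin K$. Since $K$ is closed in $K'$, there is $c\in K$ for which $n=v(z-c)$ is maximal. Then $w=(z-c)/s^n$ is a unit, and by maximality its residue class $\bar w$ is not in $k$. As $S$ is a $K$-vector space, the distances of $w\ell_N$ and $w^2\ell_N$ from $S$ also tend to zero. So for large $N$ the three residue classes
\[
\bar\ell_N,\qquad\bar w\,\bar\ell_N,\qquad\bar w^2\,\bar\ell_N
\]
are non-zero polynomials of degree at most one in the $U_i$. Write $\bar w=A/B$ with coprime polynomials $A,B$ over $k$. Then $B^2$ divides $\bar\ell_N$ and $A^2$ divides $\bar w^2\bar\ell_N$. Hence $A$ and $B$ are constant, a contradiction.

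Thus $j(y)^p\in K\cap K'^{\,p}=K^p$, so $j(E)\subset K$ and $j(E^\sep)\subset K^\sep$. Since $\rho_K$ is surjective, $j$ induces $\alpha$. By proposition \ref{prop:core} it is the only valuation preserving homomorphism that does so. Applying this to $\alpha^{-1}$ and to the identity maps of $G_K$ and $G_E$, we see that $j$ is an isomorphism and that $j(E)=K$.
\end{proof}

\subsection{Examples}

Let $k$ be algebraically closed of characteristic $p$, and let $K=k((t))$. By corollary \ref{cor:isom}, the group of filtration preserving automorphisms of $G_K$, modulo inner automorphisms, is the group of continuous automorphisms of the field $K$. The same corollary shows that the filtered group $G_K$ determines $k$. For instance, the filtered Galois groups of $\overline{\F}_p((t))$ and $\overline{\F_p(x)}((t))$ are not isomorphic, although both residue fields are countable and have trivial Galois group.

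Next let $I\subset G_{\Q_p}$ be the inertia group. It is the absolute Galois group of the completion $K$ of the maximal unramified extension of $\Q_p$. An automorphism of $I$ which preserves $I^u$ for all large $u$ is induced by a unique isometric automorphism of $K^\sep$. The latter fixes $\Q_p$ and preserves the dense subfield $\overline{\Q}_p$, so it comes from a unique element of $G_{\Q_p}$. Conjugation therefore identifies $G_{\Q_p}$ with the group of filtration preserving automorphisms of its inertia subgroup.

\begin{thebibliography}{99}

\bibitem{AS} A. Abbes and T. Saito, Ramification of local fields with imperfect residue fields, {\em Amer. J. Math.} 124 (2002), 879--920.

\bibitem{Ab00} V. Abrashkin, On a local analogue of the Grothendieck conjecture, {\em Internat. J. Math.} 11 (2000), 133--175.

\bibitem{Ab03} V. Abrashkin, An analogue of the Grothendieck conjecture for two-dimensional local fields of finite characteristic, {\em Proc. Steklov Inst. Math.} 241 (2003).

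\bibitem{Ab10} V. Abrashkin, Modified proof of a local analogue of the Grothendieck conjecture, {\em J. Théor. Nombres Bordeaux} 22 (2010), 1--50.

\bibitem{Bo} J. Borger, Conductors and the moduli of residual perfection, {\em Math. Ann.} 329 (2004), 1--30.

\bibitem{FF} L. Fargues and J.-M. Fontaine, Courbes et fibrés vectoriels en théorie de Hodge $p$-adique, {\em Astérisque} 406 (2018).

\bibitem{Fo94} J.-M. Fontaine, Le corps des périodes $p$-adiques, {\em Astérisque} 223 (1994), 59--111.

\bibitem{Fo03} J.-M. Fontaine, Presque $C_p$-représentations, {\em Doc. Math.}, Extra Volume Kato (2003), 285--385.

\bibitem{JR} M. Jarden and J. Ritter, On the characterization of local fields by their absolute Galois groups, {\em J. Number Theory} 11 (1979), 1--13.

\bibitem{Ka} K. Kato, Swan conductors for characters of degree one in the imperfect residue field case, {\em Contemp. Math.} 83 (1989), 101--131.

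\bibitem{MT} A. Minamide and S. Tsujimura, Anabelian geometry for Henselian discrete valuation fields with quasi-finite residues, RIMS preprint, 2023.

\bibitem{Mo97} S. Mochizuki, A version of the Grothendieck conjecture for $p$-adic local fields, {\em Internat. J. Math.} 8 (1997), 499--506.

\bibitem{Mo12} S. Mochizuki, Topics in absolute anabelian geometry I: generalities, {\em J. Math. Sci. Univ. Tokyo} 19 (2012), 139--242.

\bibitem{Mu} T. Murotani, Anabelian geometry of complete discrete valuation fields with ramification filtrations, RIMS preprint, 2021.

\bibitem{Sa} T. Saito, A characterization of ramification groups of local fields with imperfect residue fields, in {\em Arithmetic L-functions and Differential Geometric Methods}, Progr. Math. 338, Birkhäuser, 2021.

\bibitem{Sch} H. L. Schmid, Zur Arithmetik der zyklischen $p$-Körper, {\em J. Reine Angew. Math.} 176 (1937), 161--167.

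\bibitem{Se} J.-P. Serre, {\em Local Fields}, Graduate Texts in Mathematics 67, Springer, 1979.

\bibitem{Ta} J. Tate, $p$-divisible groups, in {\em Proceedings of a Conference on Local Fields (Driebergen, 1966)}, Springer, 1967, 158--183.

\bibitem{Wi} J.-P. Wintenberger, Le corps des normes de certaines extensions infinies de corps locaux; applications, {\em Ann. Sci. École Norm. Sup.} (4) 16 (1983), 59--89.

\bibitem{Wy} B. F. Wyman, Wildly ramified gamma extensions, {\em Amer. J. Math.} 91 (1969), 135--152.

\end{thebibliography}

\end{document}
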